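# Tight Bounds for Directed Steiner Tree in Random Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gupta, Kehne and Levin showed that online set cover has logarithmic competitive ratio when requests arrive in random order. We prove the same for directed Steiner tree, which contains set cover, non-metric facility location, node-weighted Steiner tree and group Steiner tree. Its random-order competitive ratio on $n$-vertex graphs is $\Theta(\log n)$. In quasi-polynomial time we obtain $O(\log^2 n/\log\log n)$, which matches the conditionally optimal offline ratio. The key is an entropy bound for directed trees that sums over all distance scales without losing a factor for the number of scales. In polynomial time, we match the Garg–Konjevod–Ravi offline bound for group Steiner tree. We also resolve the open problem of Gupta, Kehne and Levin on covering integer programs with box constraints.

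## 1. Introduction

In the *random-order model*, an adversary fixes $k\ge2$ requests, which arrive in uniformly random order. The algorithm does not know $k$. It must satisfy each request on arrival by irrevocably buying resources. Its competitive ratio is its expected cost divided by the offline optimum OPT.

In *directed Steiner tree* (DST) we are given a digraph $G$ with $n\ge 2$ vertices, nonnegative arc costs and a root $\rho$. A request is a vertex set $Q$, called a *group* and revealed only on arrival. It is satisfied by a path from $\rho$ to some vertex of $Q$. Singleton groups give the usual problem, stars give set cover, and undirected graphs give *group Steiner tree*.

### Previous results

For set cover with $m$ sets in adversarial order, the ratio $O(\log m\log k)$ is achievable [AAABN09]. Levin [L26] proved an unconditional randomized lower bound of $\Omega(\log m\log k/(\log\log m+\log\log k))$.

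In random order, Gupta, Kehne and Levin [GKL21] obtained $O(\log(mk))$ for set cover and for covering integer programs without upper bounds on the variables. They left the case of such *box constraints* open. Logarithmic ratios followed for non-metric facility location and set multicover [GKL24], and for node-weighted Steiner forest [KLLY26]. Gupta, Molinaro and Russo [GMR25] recast the method as online convex optimization.

For the following three problems, we know of no earlier random-order guarantee better than the adversarial-order one.

- **DST.** A polylogarithmic competitive ratio is achievable in quasi-polynomial time [CEKP18]. The best offline quasi-polynomial ratio is $O(\log^2k/\log\log k)$ [GLL19, GN20].
- **Group Steiner tree.** The known polynomial-time online ratio is $O(\log^3n\log k)$ [AAABN06]. The offline algorithm of [GKR00], with the embedding of [FRT04], gives $O(\log^2n\log k)$.
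- **Box constraints.** The known online ratio is the product of the logarithms of the row and column sparsities [GN14]. For $m$ variables this is $O(\log m\log k)$ in general.

### New results

Running times count real arithmetic operations, including $\exp$ and $\ln$.

**Theorem 1.** For every integer $1\le h\le\log_2n$, random-order DST has an $O(h\log(nk))$-competitive algorithm using time $\exp(O(n^{1/h}\log^3n))$ per request.

Suppose $k\le\mathrm{poly}(n)$, as is the case for distinct terminals. Then Theorem 1 is optimal in two regimes.

- Constant $h$ gives ratio $O(\log n)$ in time $2^{O(n^\delta)}$, for any fixed $\delta>0$. An $\Omega(\log n)$ lower bound holds regardless of running time, already for set cover [GKL21, Theorem 5.1] and undirected Steiner tree [GS20]. In adversarial order the ratio is $\Omega(\log^2n/\log\log n)$ by [L26].
- Taking $h=\Theta(\log n/\log\log n)$ gives ratio $O(\log^2n/\log\log n)$ in quasi-polynomial time. Even offline, no quasi-polynomial algorithm achieves $o(\log^2n/\log\log n)$, unless the Projection Games Conjecture fails or NP has randomized $2^{n^\delta}$-time algorithms for every $\delta>0$ [GLL19].

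Whether DST has a polynomial-time polylogarithmic approximation is open. The next theorem shows that the offline and random-order versions of this question are equivalent.

**Theorem 2.** Any offline $\alpha$-approximation for DST yields an $O(\alpha\log n\log k)$-competitive random-order algorithm, using $O(\log k)$ calls and polynomial additional time.

**Theorem 3.** Random-order group Steiner tree in undirected graphs has a polynomial-time $O(\log^2n\log k)$-competitive algorithm.

**Theorem 4.** Consider $\min\{c\cdot z: Az\ge\mathbf 1,\ 0\le z\le d,\ z\in\mathbb Z^m\}$ with $A,c\ge0$ and $d\in\mathbb Z_{\ge0}^m$, where the $k$ rows arrive in random order. There is a polynomial-time $O(\log(mk))$-competitive algorithm that satisfies all constraints exactly.

Theorem 4 is optimal when $m$ and $k$ are polynomially related, by the set cover lower bound.

### Approach

Section 2 reduces any random-order covering problem to a prediction game. In this game the order is adversarial, but predictions can be changed for free.

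Earlier algorithms learn a fractional solution and round it. For DST, the natural LP has a polynomial integrality gap [LL22], so we learn a distribution over trees instead.

A tree of length $b$ can be described to accuracy $r$ with about $(b/r)\log n$ bits. If learning a bit at this scale costs $r$, each scale costs $b\log n$, for a total of $b\log^2n$. Section 3 shows that all scales together cost only $O(b\log n)$. The information needed at one scale is at most the mutual information between two interleaved samples of the tree, and these terms telescope. Sections 4 and 5 turn this bound into an algorithm.

## 2. From learning to random order

A *covering problem* has a finite set of resources with nonnegative costs. A request $q$ is a nonempty upward-closed family of resource sets, namely those that satisfy it.

Let $\mathrm{res}(q\mid S)$ be the least cost of a set $Y$ such that $S\cup Y$ satisfies $q$. It is nonincreasing in $S$, and $\mathrm{res}(q\mid\emptyset)\le\mathrm{OPT}$. For a distribution $D$ over resource sets, define
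$$\mathrm{loss}(D,q)=\min\Big\{\lambda\ge0:\ \Pr_{S\sim D}[\mathrm{res}(q\mid S)\le\lambda]\ge\tfrac34\Big\}.$$

**Definition.** An *$(\alpha,\gamma)$-learner* is a deterministic procedure that receives a budget $\beta>0$ and reads an arbitrary request sequence.

- Before reading $q_t$, it outputs a *prediction* $D_t$ with $\mathbb E_{S\sim D_t}c(S)\le\alpha\beta$.
- After reading $q_t$, it *reports* a number $\lambda_t\in[0,\infty]$ with $\lambda_t\ge\mathrm{loss}(D_t,q_t)$.
- If the requests read so far have a solution of cost at most $\beta$, then $\sum_t\lambda_t\le\gamma\beta$.

**Theorem 5.** An $(\alpha,\gamma)$-learner, together with a 2-approximation algorithm for the augmentation problem $\mathrm{res}(q\mid S)$, gives an $O(\alpha\log k+\gamma+1)$-competitive random-order algorithm.

The proof applies online-to-batch conversion (see [CCG04]) in doubling epochs.

*Proof.* **Removing the budget.** Let $\kappa(q)$ be the cost of the approximate solution for $\mathrm{res}(q\mid\emptyset)$. We work in phases. The first phase has budget $0$, predicts $\emptyset$ and reports $\kappa(q_t)$. A phase with budget $\beta$ ends at the request $q$ that makes the sum of its reports exceed $\gamma\beta$. The next phase runs a fresh learner with budget $\beta'=\max(2\beta,\kappa(q))$.

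A phase ends only if $\beta<\mathrm{OPT}$, so every budget is at most $2\,\mathrm{OPT}$ and the budgets sum to at most $4\,\mathrm{OPT}$. The loss in a completed phase is at most $\gamma\beta+\beta'$, and in an uncompleted phase at most $\gamma\beta$. We thus obtain predictions $D_t$, determined by $q_1,\dots,q_{t-1}$, of expected cost at most $2\alpha\,\mathrm{OPT}$. For every order they satisfy
$$\sum_t\mathrm{loss}(D_t,q_t)\le4(\gamma+1)\,\mathrm{OPT}.\tag{1}$$

**The algorithm.** Epoch $i\ge0$ consists of the times $2^i\le t<2^{i+1}$. At the start of epoch $i\ge1$, choose a uniformly random time $\tau_i$ of epoch $i-1$, sample $S_i\sim D_{\tau_i}$, and buy $S_i$. Satisfy each arriving request by a 2-approximate augmentation.

The samples cost at most $2\alpha\,\mathrm{OPT}\log_2k$ in expectation.

To bound the augmentations, fix a time $t$ in epoch $i$, and condition on the order and on all $\tau_j$. The events
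$$\mathrm{res}(q_t\mid S_j)\le\mathrm{loss}(D_{\tau_j},q_t),\qquad j=1,\dots,i,$$
are independent, and each has probability at least $3/4$. Considering the last one that occurs, the expected residual cost of $q_t$ is at most
$$4^{-i}\,\mathrm{OPT}+\sum_{j=1}^i4^{j-i}\,\mathrm{loss}(D_{\tau_j},q_t).$$

For $\tau<t$, the sequences $(q_1,\dots,q_{\tau-1},q_t)$ and $(q_1,\dots,q_\tau)$ have the same distribution. Hence $\mathbb E\,\mathrm{loss}(D_{\tau_j},q_t)=2^{1-j}\Lambda_{j-1}$, where $\Lambda_j$ is the expected contribution of epoch $j$ to the left side of (1). Summing over $t$, the expected total residual cost is at most
$$\sum_{i\ge0}2^{-i}\,\mathrm{OPT}+\sum_{j\ge1}2\Lambda_{j-1}\sum_{i\ge j}2^{j-i}\le\big(2+16(\gamma+1)\big)\mathrm{OPT}.$$
The augmentations cost at most twice this. ∎

## 3. The entropy of directed trees

Let $\Gamma$ be a digraph with $N\ge2$ vertices and unit arc lengths. For nonempty vertex sets $A,B$, let $d(A,B)$ be the length of a shortest path from $A$ to $B$, and put
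$$\Delta(A,B)=\max\Big\{\max_{v\in B}d(A,v),\ \max_{v\in A}d(B,v)\Big\}.$$
A subgraph stands for its vertex set in this notation. The function $\Delta$ is symmetric. For every vertex set $Q$,
$$d(A,Q)\le d(B,Q)+\Delta(A,B),\tag{2}$$
and so $\Delta$ satisfies the triangle inequality.

**Lemma 6.** Let $(T_s)_{s\in\mathcal S}$ be a finite nonempty family of out-trees in $\Gamma$ with a common root $u$, each with at most $b$ arcs, where $b\ge1$. Write $B(s,r)=\{s':\Delta(T_s,T_{s'})\le r\}$. There is a distribution $\pi$ on $\mathcal S$ such that every $s$ satisfies $\pi(s)\ge1/(2|\mathcal S|)$ and
$$F_s(\pi):=\sum_{r\in\{4,8,16,\dots\}}r\ln\frac1{\pi(B(s,r))}\ \le\ b\,(6+4\ln N).$$

In the language of Fernique and Talagrand, $\pi$ is a majorizing measure for the $\gamma_1$ functional [T14]. The minimax step below is standard in that theory (see [BDOS21]).

*Proof.* All the trees contain $u$, so their pairwise distances are at most $b$. Thus terms with $r\ge b$ vanish.

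Let $\mu$ be any distribution on $\mathcal S$ and draw $s\sim\mu$. We first show
$$\mathbb E\,F_s(\mu)\le4b(1+\ln N).\tag{3}$$

For a power of two $\ell$ and $\theta\in\mathbb Z/\ell\mathbb Z$, let $X_{\ell,\theta}$ be the set of non-root vertices of $T_s$ whose depth is congruent to $\theta$ modulo $\ell$. Put
$$\Phi_\ell=\sum_{\theta}\mathsf H(X_{\ell,\theta}),$$
where $\mathsf H$ is Shannon entropy in nats.

Every random vertex set $X$ has $\mathsf H(X)\le\mathbb E|X|\ln N+1$. This is Gibbs' inequality against the distribution giving a set $x$ probability $N^{-|x|}(1+1/N)^{-N}$. For fixed $\ell$, the sets $X_{\ell,\theta}$ have total size at most $b$. Therefore
$$0\le\Phi_\ell\le b\ln N+\ell.\tag{4}$$

Every vertex of $T_s$ is reached within $\ell$ steps from $\{u\}\cup X_{\ell,\theta}$. So two trees with the same set $X_{\ell,\theta}$ are at $\Delta$-distance at most $\ell$.

Fix $\ell\ge2$ and $\theta$, and write $X=X_{\ell,\theta}$ and $Y=X_{\ell,\theta+\ell/2}$. Let $\mathcal Y_x$ be the support of $Y$ given $X=x$. If $Y(s')\in\mathcal Y_{X(s)}$, then some $s''$ has $X(s'')=X(s)$ and $Y(s'')=Y(s')$. Hence $s'\in B(s,2\ell)$.

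A distribution supported on a set of reference probability $a$ has relative entropy at least $\ln(1/a)$. Applying this to the law of $Y$ given $X=x$, we get
$$\mathbb E\ln\frac1{\mu(B(s,2\ell))}\le\mathbb E_{x\sim X}\ln\frac1{\Pr[Y\in\mathcal Y_x]}\le I(X;Y).$$

On the other hand, $X\cup Y=X_{\ell/2,\theta}$, so
$$I(X;Y)\le\mathsf H(X)+\mathsf H(Y)-\mathsf H(X_{\ell/2,\theta}).$$
Summing over the $\ell$ values of $\theta$ gives
$$\ell\cdot\mathbb E\ln\frac1{\mu(B(s,2\ell))}\le2\Phi_\ell-2\Phi_{\ell/2}.$$
The right side telescopes over the powers of two with $2\le\ell\le b$. With $r=2\ell$ and (4), this proves (3).

Now let $\Pi$ be the compact convex set of distributions with all masses at least $1/(2|\mathcal S|)$. Each $F_s$ is continuous and convex on $\Pi$. By the minimax theorem,
$$\min_{\pi\in\Pi}\max_sF_s(\pi)=\max_\mu\min_{\pi\in\Pi}\mathbb E_{s\sim\mu}F_s(\pi).$$
Given $\mu$, let $\pi$ be the average of $\mu$ and the uniform distribution. Then $F_s(\pi)\le F_s(\mu)+2b\ln2$, and (3) completes the proof. ∎

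## 4. Learning on AND–OR trees

An *AND–OR tree* is a finite rooted tree that alternates between *nodes* and *actions*. The root is a node. Each node has a nonempty set of actions, and each action has zero or more child nodes.

Each node $y$ has a weight $w(y)>0$, and the children of its actions have weight $w(y)/2$. *Level $w$* consists of the nodes of weight $w$ and their actions. A level *branches* if one of its actions has more than one child.

A *plan* $\sigma$ chooses an action at the root and, recursively, at every child of a chosen action. A *policy* $p$ gives each node $y$ a distribution $p_y$ over its actions. Choosing independently according to $p$ produces a random plan.

A *target* $M$ is a set of actions at a single level $w$. Set $f(a)=\mathbf 1[a\in M]$ for actions at that level, and work upwards by
$$f(y)=\sum_ap_y(a)f(a),\qquad f(a)=\min\Big\{1,\sum_{y\text{ child of }a}f(y)\Big\}.$$
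Let $\mathrm{flow}_p(M)=f(\text{root})$. The next lemma is a form of the rounding analysis of [GKR00].

**Lemma 7.** If at most $j$ levels branch, a random plan meets $M$ with probability at least $\mathrm{flow}_p(M)/(j+1)$.

*Proof.* At the target level, $f$ equals the probability of meeting $M$. Suppose that from every node $y$ of some level this probability is at least $f(y)/i$, where $i\ge1$. An action $a$ one level higher with at most one child inherits the bound $f(a)/i$. With several children, its probability is at least
$$1-e^{-f(a)/i}\ge\frac{f(a)}{i+f(a)}\ge\frac{f(a)}{i+1}.$$
Averaging over actions preserves these bounds. ∎

Our update resembles mirror descent with a dilated entropy [HGPS10]. Because the weights decrease geometrically, its progress does not depend on the depth of the tree.

**Lemma 8.** Let $p$ have full support, and let $M$ be a target at level $w$ with $\mathrm{flow}_p(M)<1/16$. In linear time one can compute a policy $p'$ with full support such that every plan $\sigma$ meeting $M$ satisfies
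$$\sum_{(y,a)\in\sigma}w(y)\ln\frac{p'_y(a)}{p_y(a)}\ge\frac w2.$$

*Proof.* Set $\Psi(a)=w\,\mathbf 1[a\in M]$ at level $w$, and work upwards by
$$\Psi(y)=w(y)\ln\sum_ap_y(a)e^{\Psi(a)/w(y)},\qquad\Psi(a)=\min\Big\{w,\sum_{y\text{ child of }a}\Psi(y)\Big\}.$$
All values lie in $[0,w]$. Using $\ln x\le x-1$, and $e^z\le1+z+z^2$ for $z\in[0,1]$, we get
$$\Psi(y)\le\Big(1+\frac w{w(y)}\Big)\sum_ap_y(a)\Psi(a).$$
Induction over the levels gives
$$\Psi(\text{root})\le w\,\mathrm{flow}_p(M)\prod_{i\ge0}(1+2^{-i})\le\frac{e^2w}{16}<\frac w2.$$

Call an action *saturated* if $\Psi(a)=w$. At each node of weight at least $w$ that is not below a saturated action, set
$$p'_y(a)=p_y(a)\,e^{(\Psi(a)-\Psi(y))/w(y)}.$$
Leave all other nodes unchanged.

The sum in the statement is now $\sum(\Psi(a)-\Psi(y))$ over the updated nodes of $\sigma$. For an unsaturated action above level $w$, the term $\Psi(a)$ cancels the terms $-\Psi(y)$ of its children. An unsaturated action at level $w$ has value $0$. What remains is $-\Psi(\text{root})$, plus $w$ for each topmost saturated action of $\sigma$. There is at least one such action because $\sigma$ meets $M$. ∎

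**Corollary 9.** Start with a policy $p^0$ of full support, and apply Lemma 8 successively to targets $M_t$ at levels $w_t$. Suppose that a nonempty set $\mathcal G_y$ of *good* actions is specified at the root and, recursively, at every child of a good action. Call a plan good if it uses only good actions. If every good plan meets every $M_t$, then
$$\sum_tw_t\le2\max_{\sigma\text{ good}}\ \sum_{y\in\sigma}w(y)\ln\frac1{p^0_y(\mathcal G_y)}.$$

*Proof.* Let $p$ be the final policy. Since $p_y(\mathcal G_y)\le1$, some $a\in\mathcal G_y$ has $p_y(a)/p_y^0(a)\le1/p_y^0(\mathcal G_y)$. Form a good plan from such actions, and sum Lemma 8 over $t$ for this plan. ∎

## 5. Proof of Theorem 1

We construct an $(O(h),O(h\log n))$-learner. Augmenting for one group is a shortest-path problem, so Theorem 5 then gives the claimed ratio.

### 5.1 Unit lengths

We may assume that $G$ has no loops or parallel arcs. Given $\beta$, put $\varepsilon=\beta/n^2$, and let $L$ be the power of two in $[2n^2,4n^2)$.

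Form $\Gamma$ by deleting the arcs of cost more than $\beta$ and replacing every other arc $e$ by a path of $\max(1,\lceil c_e/\varepsilon\rceil)$ unit arcs. Then $\Gamma$ has $N\le n^4$ vertices. Every out-tree of $G$ of cost at most $\beta$ becomes an out-tree with at most $L$ arcs. All distances below are measured in $\Gamma$.

Let $R$ be a subgraph of $\Gamma$ in which every vertex is reachable from $\rho$, and let $|R|$ be its number of arcs. Let $S(R)$ consist of the arcs of $G$ that have at least half of their unit arcs in $R$. Then
$$c(S(R))\le2\varepsilon|R|,\qquad\mathrm{res}(Q\mid S(R))\le2\varepsilon\,d(R,Q).\tag{5}$$
For the second inequality, add to $R$ a shortest path from $R$ to $Q$. The result contains a path from $\rho$ to $Q$ made of whole arcs of $G$. Each such arc outside $S(R)$ has more than half of its unit arcs on the added path.

### 5.2 Tasks and splits

We describe trees recursively, in the spirit of [GLL19, GN20]. Put $J=2h\le\log_2L$. Choose powers of two
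$$L=b_0>b_1>\dots>b_J=1\quad\text{with}\quad K_i:=b_i/b_{i+1}\le2L^{1/J}\le4n^{1/h}.$$

A *stage-$i$ task* is a triple $\tau=(u,W,b)$, consisting of a vertex $u$ of $\Gamma$, a vertex set $W$ and an integer $0\le b\le b_i$. A *realization* of $\tau$ is a subgraph with at most $b$ arcs that contains $\{u\}\cup W$ and in which every vertex is reachable from $u$.

A stage-$J$ task is *feasible* if it has a realization, and we fix one for each such task. For $i<J$, a *split* of $\tau$ is a list of feasible stage-$(i+1)$ tasks $(u_j,W_j,b'_j)$, $j=1,\dots,\nu$, with $1\le\nu\le3K_i$, such that:

1. $u_j\in\{u\}\cup W_1\cup\dots\cup W_{j-1}$ for each $j$;
2. the sets $W_j$ are disjoint and their union is $(W\cup\{u_1,\dots,u_\nu\})\setminus\{u\}$;
3. $\sum_jb'_j\le b$.

Let $\mathcal S_\tau$ be the set of splits of $\tau$, and call $\tau$ *feasible* if $\mathcal S_\tau\neq\emptyset$.

By these conditions, a union of realizations of the tasks in a split realizes $\tau$. In particular, every feasible task has a realization. The initial task $(\rho,\emptyset,L)$ is feasible, by repeatedly using the one-element split $(\rho,\emptyset,0)$.

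The *portals* of a split $s$ are $P(s)=\{u_1,\dots,u_\nu\}$. Write
$$B_\tau(s,r)=\{s'\in\mathcal S_\tau:\Delta(P(s),P(s'))\le r\}.$$

**Lemma 10.** For each feasible stage-$i$ task $\tau$ with $i<J$, one can compute in time $\mathrm{poly}(n,|\mathcal S_\tau|)$ a distribution $\pi_\tau$ on $\mathcal S_\tau$ such that every $s$ satisfies $\pi_\tau(s)\ge1/(2|\mathcal S_\tau|)$ and
$$\sum_{b_{i+1}\le w<b_i}w\ln\frac1{\pi_\tau(B_\tau(s,6w))}=O(b_i\log n).$$
The sum is over powers of two.

*Proof.* For each split $s$, take a union of realizations of its tasks, and let $T_s$ be a spanning out-tree of this union rooted at $u$. It has at most $b_i$ arcs, and $\Delta(T_s,P(s))\le b_{i+1}$. Hence, for $w\ge b_{i+1}$,
$$\Delta(T_s,T_{s'})\le4w\ \Longrightarrow\ \Delta(P(s),P(s'))\le6w.$$
Existence now follows from Lemma 6.

To compute $\pi_\tau$, minimize the maximum over $s$ of the displayed sum, subject to the lower bounds on the masses. This is a convex problem whose subgradients have entries of size at most $2L|\mathcal S_\tau|$. Projected subgradient descent therefore reaches additive error $1$ in the stated time. ∎

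### 5.3 The AND–OR tree

Each task chooses its split through a sequence of increasingly accurate guesses.

- A stage-$i$ task $\tau$ starts at a node of weight $b_i/2$, whose actions are all the splits in $\mathcal S_\tau$.
- An action $s$ at level $w>b_{i+1}$ has one child. This child belongs to the same task, and its action set is $B_\tau(s,9w)$.
- An action $s$ at level $b_{i+1}$ is *final*. Its children are starting nodes for the tasks listed in $s$, unless $i+1=J$, in which case it has none.

The root is the starting node of $(\rho,\emptyset,L)$. Nodes reached by different histories are distinct. The levels are $L/2,L/4,\dots,1$, and at most $J-1$ of them branch. At a node belonging to $\tau$, the initial policy $p^0$ is $\pi_\tau$ conditioned on the available actions.

For a plan $\sigma$, let $R(\sigma)$ be the union of the fixed realizations of the stage-$J$ tasks in its final actions. Then $R(\sigma)$ realizes $(\rho,\emptyset,L)$ and contains the portals of every final action of $\sigma$.

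Suppose $\sigma$ contains an action $s$ at level $w$. The portals of the final action for that task are within $\Delta$-distance $9(w+w/2+\cdots)\le18w$ of $P(s)$. So by (2),
$$d(R(\sigma),Q)\le d(P(s),Q)+18w.\tag{6}$$

### 5.4 The learner

**Prediction.** Let $F$ be the set of arcs of $G$ of cost at most $50\varepsilon$. Sample $32J$ independent plans from the current policy $p$, and take the union of $F$ and their sets $S(R(\sigma))$. By (5), the cost is at most $50\beta+64J\varepsilon L=O(h\beta)$.

**Report and update.** On request $Q$, report $\infty$ if $d(\rho,Q)>L$. Otherwise define, for each level $w$, the target
$$M_w=\{\text{actions }s\text{ at level }w:\ d(P(s),Q)\le7w\}.$$
If $\mathrm{flow}_p(M_w)\ge1/16$ for all $w$, report $0$. Otherwise take the largest $w$ with $\mathrm{flow}_p(M_w)<1/16$, report $100\varepsilon w$, and update $p$ by Lemma 8 with target $M_w$.

**The reports bound the loss.** Suppose $\mathrm{flow}_p(M_w)\ge1/16$. By Lemma 7, some sampled plan meets $M_w$ with probability at least $1-e^{-2}>3/4$. By (5) and (6), that plan leaves residual cost at most $50\varepsilon w$.

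If the report is $0$, apply this with $w=1$. An augmentation of cost at most $50\varepsilon$ lies in $F$, so the loss is $0$.

If the report is $100\varepsilon w$ with $w<L/2$, apply it at level $2w$. If $w=L/2$, use $d(\rho,Q)\le L=2w$ and (5).

### 5.5 The sum of the reports

Suppose the requests have a solution of cost at most $\beta$. Then $\Gamma$ contains an out-tree $T^*$ rooted at $\rho$, with at most $L$ arcs, that meets every group. In particular, no report is infinite.

**Cutting a tree into pieces.** Let $\delta\ge1$ be an integer. An out-tree with $a$ arcs can be partitioned into at most $1+2a/\delta$ arc-disjoint out-trees with at most $\delta$ arcs each, as follows.

While at least $\delta$ arcs remain, take a deepest vertex $v$ with at least $\delta$ arcs below it. A *branch* at $v$ is an arc to a child together with that child's subtree, and each branch has at most $\delta$ arcs. Some union of branches has between $\delta/2$ and $\delta$ arcs: either one branch does, or we add branches until reaching $\delta/2$. Remove this union as a piece, keeping $v$ in the tree.

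List the remainder first, even if it is only the root. Then list the other pieces in reverse order of removal. The root of each later piece belongs to an earlier piece.

**True tasks.** Associate $T^*$ with the initial task. Given a stage-$i$ task $(u,W,b)$ and its piece, partition the piece with $\delta=b_{i+1}$. This gives at most $1+2K_i\le3K_i$ new pieces, with roots $u_j$ and arc counts $b'_j$. Assign each vertex of $(W\cup\{u_1,u_2,\dots\})\setminus\{u\}$ to the first new piece containing it. This defines the sets $W_j$.

Conditions 1–3 hold, and each new task is realized by its piece. By backward induction on the stage, all these *true tasks* are feasible. Each one of stage less than $J$ thus has a *true split* $s^*$.

Let $n_i$ be the number of true stage-$i$ tasks. We have $n_0=1$ and $n_i\le n_{i-1}+2L/b_i$. Using also condition 2,
$$n_i\le\frac{4L}{b_i},\qquad\sum_{\text{true stage-}i\text{ tasks}}|W|\le n_1+\dots+n_i\le\frac{8L}{b_i}.\tag{7}$$

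**Good actions.** We define these from the root down. At a node of weight $w$ belonging to a true stage-$i$ task $\tau$, let
$$\mathcal G_y=\begin{cases}B_\tau(s^*,6w)&\text{if }w>b_{i+1},\\ \{s^*\}&\text{if }w=b_{i+1}.\end{cases}$$
These actions are available, because good actions of the same task at levels $w$ and $w/2$ have portals within distance $6w+3w=9w$. A good plan visits exactly the true tasks.

Every good plan meets every target $M_w$. To see this, let $b_{i+1}\le w<b_i$. The group $Q$ meets some stage-$(i+1)$ piece of $T^*$. The root of that piece is a portal of the true split $s^*$ of its parent, so $d(P(s^*),Q)\le b_{i+1}\le w$. By (2), the good action $s$ chosen for that parent at level $w$ has $d(P(s),Q)\le7w$.

**Applying Corollary 9.** A split is determined by its roots, its budgets and the assignment in condition 2. Hence
$$|\mathcal S_\tau|\le3K_i\,(N(L+1))^{3K_i}(3K_i)^{|W|+3K_i}=n^{O(K_i+|W|)}.\tag{8}$$
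Also $p_y^0(\mathcal G_y)\ge\pi_\tau(\mathcal G_y)$. By Lemma 10, a true stage-$i$ task therefore contributes at most
$$O(b_i\log n)+b_{i+1}\ln(2|\mathcal S_\tau|)=O\big(b_i(1+|W|)\log n\big)$$
to the sum in Corollary 9. By (7), each stage contributes $O(L\log n)$. The reports thus sum to
$$100\varepsilon\sum_tw_t=O(\varepsilon JL\log n)=O(h\beta\log n).$$

### 5.6 Running time

Let $K=4n^{1/h}$. By condition 2, only stage-$i$ tasks with $|W|\le3Ki$ occur. There are $n^{O(KJ)}$ such tasks, each with $n^{O(KJ)}$ candidate splits by (8). Feasibility can therefore be computed by dynamic programming from stage $J$ upwards.

The AND–OR tree has $O(\log n)$ levels, so its size is at most
$$n^{O(KJ\log n)}\le\exp(O(n^{1/h}\log^3n)).$$
All operations take time polynomial in this bound. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

Serve each request by a cheapest augmentation. After request $t=1,2,4,\dots$, run the offline algorithm on the first $t$ requests and buy its output. A group becomes an ordinary terminal by adding a new vertex with zero-cost arcs from the members of the group.

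The case $\mathrm{OPT}=0$ is trivial. Otherwise, for the analysis, put $\beta=\alpha\,\mathrm{OPT}$ and define $\Gamma,\varepsilon,L$ as in Section 5.1. Let $\mathcal T$ be the family of out-trees of $G$ rooted at $\rho$ with cost at most $\beta$, viewed in $\Gamma$. Let $\pi$ be given by Lemma 6 for $\mathcal T$, with $b=L$.

Fix a power of two $t<k$. The output bought after time $t$ contains a tree $T\in\mathcal T$ that meets the first $t$ groups. Condition on the set $U$ of the first $\min(2t,k)$ requests, and call the first $t$ of them *old*. Any fixed $j$ requests of $U$ are all non-old with probability at most $2^{-j}$.

For $Z\in\mathcal T$, let $U_r(Z)=\{Q\in U:d(Z,Q)>r\}$. Define
$$Y_r=\sum_{Z\in\mathcal T}\pi(Z)\,2^{|U_r(Z)|}\,\mathbf 1[U_r(Z)\text{ contains no old request}].$$
Then $\mathbb EY_r\le1$.

If $Z\in B(T,r)$, then (2) shows that $U_r(Z)$ contains no old request and that $U_r(Z)\supseteq U_{2r}(T)$. Hence $Y_r\ge\pi(B(T,r))\,2^{|U_{2r}(T)|}$. Since $\log_2Y_r\le Y_r$,
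$$|U_{2r}(T)|\le\log_2\frac1{\pi(B(T,r))}+Y_r.$$
Every request has $d(T,Q)\le L$. Lemma 6 now gives
$$\mathbb E\sum_{Q\in U:\ d(T,Q)>8}d(T,Q)\le\mathbb E\sum_{r=4,8,\dots,L}4r\,|U_{2r}(T)|=O(L\log n).$$

By (5), the requests at times in $(t,2t]$ with $d(T,Q)>8$ cost $O(\beta\log n)$ in expectation. Each of the others costs at most $16\varepsilon$. At most $n^2$ requests in the whole run have positive cost, since each buys a new arc, so these others cost at most $16\beta$ overall.

The first request costs at most OPT, and each offline output costs at most $\beta$. Summing over the $O(\log k)$ values of $t$ proves the theorem. ∎

## 7. Polynomial-time learners

Both remaining theorems use a standard multiplicative-weights bound.

Let $I$ be a set of resources with positive costs. Maintain weights $\omega_j$, initially $1$, and set
$$x_j=\frac{\beta\,\omega_j}{c_j\sum_{i\in I}\omega_i}\qquad(j\in I).$$
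Thus $c\cdot x\le\beta$. Fix an unknown $z\in\{0,1\}^I$ with $c\cdot z\le\beta$. A *certificate* is a pair $(g,b)$ with
$$0\le g\le c,\qquad g\cdot x\le b/4,\qquad g\cdot z\ge b.$$
On receiving one, multiply each $\omega_j$ by $1+g_j/c_j$.

**Lemma 11.** The values $b$ of all certificates sum to at most $3\beta\ln(|I|+1)$.

*Proof.* Let their sum be $B>0$. Each update multiplies the total weight by $1+g\cdot x/\beta\le e^{b/(4\beta)}$.

Since $(\sum g)\cdot z\ge B$ and $c\cdot z\le\beta$, some $j$ has $\sum g_j/c_j\ge B/\beta$. As $1+y\ge2^y$ on $[0,1]$, its final weight is at least $2^{B/\beta}$. Hence $2^{B/\beta}\le|I|e^{B/(4\beta)}$. The claim follows from $\ln2-1/4>1/3$. ∎

In both applications, $z$ is the restriction to $I$ of a solution of cost at most $\beta$. The reports bound the loss whether or not such a solution exists.

### 7.1 Group Steiner tree: proof of Theorem 3

Contract the zero-cost edges and restrict to the component of $\rho$. By [FRT04], we can sample in polynomial time a rooted tree with these properties:

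- Its leaves are the vertices of $G$, and they all have the same depth.
- Edges at the same depth have equal length, and the length halves at each step down.
- Distances between leaves dominate those in $G$ and have expected stretch $O(\log n)$.

Map each tree node to a leaf below it. A tree edge of length $\lambda$ then maps to a path in $G$ of cost at most $4\lambda$. The expected optimum on the tree is $O(\log n)\,\mathrm{OPT}$. By Theorem 5, it suffices to give an $(O(\log n),O(\log n))$-learner on the tree.

**Setup.** Given $\beta$, let $o$ be the highest ancestor of $\rho$ reachable by edges of length at most $\beta$. A solution of cost at most $\beta$ connects $\rho$ to each group within the subtree of $o$.

Let $F$ consist of the $\rho$–$o$ path and all edges of length at most $\beta/n$. There are at most $n$ edges at each depth, so $c(F)\le4\beta$. Call the edges below $o$ of length more than $\beta/n$ *long*. They have $D\le1+\log_2n$ distinct lengths. Let $I$ be the set of long edges outside $F$.

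**Prediction.** Give each $e\in I$ capacity $x_e$, and each edge of $F$ capacity $1$. For a long edge $e$, let $\bar x_e$ be the minimum of $1$ and the capacities on the path from $o$ through $e$. Keep $e$ independently with probability $\bar x_e/\bar x_{\mathrm{parent}(e)}$, where the denominator is $1$ for edges at $o$. Take the component of $o$.

Each edge $e$ lies in this component with probability $\bar x_e$, so its edges in $I$ have expected cost at most $\beta$. The prediction is the union of $F$ and $8(D+1)$ independent such components. Its expected cost is $O(\beta\log n)$.

**Report and update.** If $Q$ has no leaf in the subtree of $o$, report $\infty$. Otherwise, for each length $\lambda$ of a long edge, let $M_\lambda$ be the set of long edges of length $\lambda$ with a leaf of $Q$ below them. Let $\varphi_\lambda$ be the maximum flow from $o$ to their lower endpoints, capped at $1$. Replacing the capacities by $\bar x$ does not change $\varphi_\lambda$.

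View each long edge as an AND–OR node with actions *keep* and *drop*. The children of *keep* are its long child edges. Add a root with one action, whose children are the long edges at $o$.

Multiplying the value $f$ of edge $e$ by $\bar x_{\mathrm{parent}(e)}$ turns the recursion of Section 4 into the maximum-flow recursion on a tree. So the *keep* actions of $M_\lambda$ have flow $\varphi_\lambda$. By Lemma 7, if $\varphi_\lambda\ge1/4$, the prediction connects $\rho$ to the lower endpoint of an edge of $M_\lambda$ with probability at least $1-e^{-2}$.

If $\varphi_\lambda\ge1/4$ for all $\lambda$, the loss is $0$, because all shorter edges lie in $F$. Report $0$.

Otherwise take the largest $\lambda$ with $\varphi_\lambda<1/4$, and report $2\lambda$. This bounds the loss, since the lower endpoints of $M_{2\lambda}$ are within $2\lambda$ of $Q$. If $\lambda$ is the largest length below $o$, then $o$ itself is within $2\lambda$ of $Q$.

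A minimum cut $C$ for $\varphi_\lambda$ has capacity less than $1/4$. It therefore lies in $I$, and we may take all its edges to have length at least $\lambda$. Any solution of cost at most $\beta$, together with $F$, crosses $C$, so it contains an edge of $C$. Thus $(\lambda\mathbf 1_C,\lambda)$ is a certificate, and we update with it. By Lemma 11, the reports sum to $O(\beta\log n)$. ∎

### 7.2 Box constraints: proof of Theorem 4

**Reduction to binary variables.** For variable $j$, let $\ell$ be maximal with $2^\ell-1\le d_j$. Replace the variable by *bundles* of $1,2,\dots,2^{\ell-1}$ units, and one bundle of $d_j-2^\ell+1$ units if this number is positive. Their subset sums are exactly $0,1,\dots,d_j$. The problem is thus equivalent to buying a set $S$ of bundles, with each row requiring $a(S):=\sum_{j\in S}a_j\ge1$. From now on, $j$ indexes bundles.

Given $\beta$, let $F$ be the set of bundles of cost at most $\beta/m$, and let $I$ be those with cost in $(\beta/m,\beta]$. Then $c(F)\le3\beta$ and $|I|\le m(\log_2m+2)$. Every solution of cost at most $\beta$ lies in $F\cup I$.

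**Prediction.** Take $F$, and take each $j\in I$ independently with probability $\min(1,32x_j)$. The expected cost is at most $35\beta$.

**Report and update.** On row $a$, report $\infty$ if $a(F\cup I)<1$. Otherwise, for $S\supseteq F$ with $a(S)<1$, define a vector on $I$ by
$$a^S_j=\min\Big\{1,\frac{a_j}{1-a(S)}\Big\}\quad(j\notin S),\qquad a_j^S=0\quad(j\in S).$$
Every solution contained in $F\cup I$ satisfies the knapsack-cover inequality $a^S\cdot z\ge1$ [CFLP00]. Indeed, its bundles outside $S$ have total $a$-weight at least $1-a(S)$.

We run the primal–dual procedure of Carnes and Shmoys [CS08] with an extra stopping rule. Start with $g=0$, $b=0$ and
$$S=S_0:=F\cup\{j\in I:32x_j\ge1\}.$$
While $a(S)<1$ and $a^S\cdot x<1/4$, do the following:

1. Increase $(g,b)$ in the direction $(a^S,1)$ until $g_j=c_j$ for some $j\in I\setminus S$.
2. Add one such $j$ to $S$.

Each step is finite because $a(F\cup I)\ge1$. By construction, the final pair $(g,b)$ is a certificate. Update with it and report $2b$. By Lemma 11, the reports sum to $O(\beta\log(2m))$.

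**The report bounds the loss.** Let $S_1$ be the final set. For the set $S$ at any step, $\sum_{j\in S_1\setminus S}a^S_j\le2$. This is because the last bundle added contributes at most $1$, and the others together do not complete the row. Therefore
$$c(S_1\setminus S_0)=\sum_{j\in S_1\setminus S_0}g_j\le2b.$$

The prediction always contains $S_0$. If $a(S_1)\ge1$, the loss is thus at most $2b$.

Otherwise $a^{S_1}\cdot x\ge1/4$. Let $Z$ be the total $a^{S_1}$-weight of the sampled bundles. It is a sum of independent $[0,1]$-valued variables with mean $\mu\ge8$. By Chebyshev's inequality,
$$\Pr[Z<1]\le\frac{\mu}{(\mu-1)^2}\le\frac8{49}<\frac14.$$
When $Z\ge1$, adding $S_1\setminus S_0$ to the prediction satisfies the row. So again the loss is at most $2b$.

We have an $(O(1),O(\log(2m)))$-learner. For augmentation, run the same procedure from the set already bought, with all bundles allowed and $x=0$. It pays at most $2b$. Every feasible augmentation has $g$-weight at least $b$, and hence cost at least $b$. This is the required 2-approximation, and Theorem 5 completes the proof. ∎
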